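\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dm}{\diamond}
\newcommand{\val}{\mathsf{val}}
\newcommand{\sys}{\mathcal S}
\newcommand{\ra}{\rightarrow}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Rewriting systems for one-relator groups]{HNN extensions and finite complete rewriting systems for one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification}. 20F05; 20F10, 20E06, 20F65, 68Q42}

\begin{abstract}
We prove that every finitely generated one-relator group has a finite complete rewriting system. In particular all of these groups are autostackable, and Baumslag's nonmetabelian group has a finite complete rewriting system. The proof carries out Magnus's induction for rules that rewrite paths in a finite graph instead of words. The graph is removed at the end, by changing the last HNN splitting so that its base group acquires a large free factor.
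\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A finite complete rewriting system for a group is a finite list of replacement rules which, applied in any order, carry each word to a unique normal form. Such a system solves the word problem, gives a regular language of normal forms, and makes the group autostackable~\cite{bhh}. Magnus solved the word problem for one-relator groups in 1932, but it has remained open whether every one-relator group has a finite complete rewriting system; see~\cite{ok}, \cite[Problem~2.9]{ddm}, \cite[Section~1.8.3]{lnb} and~\cite{gl}. In this paper we show that it does.

The closest earlier work is that of Gray and Linton~\cite{gl}. They construct such systems for finitely generated virtually free-by-cyclic groups, and hence for one-relator groups with torsion and for those whose relator has primitivity rank different from $2$. Together with the recent preprints~\cite{oa1,oa2}, this covers the one-relator groups with no Baumslag--Solitar subgroup. That approach passes to subgroups of finite index, and it does not reach groups such as Baumslag's nonmetabelian group~\cite{baumslag}, whose finite quotients are all cyclic. Hermiller and Mart\'inez-P\'erez~\cite{hmp} proved that this group is autostackable, and recorded as open the question of whether it has a finite complete rewriting system. Our proof does not depend on these results.

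The natural plan is to climb the Magnus hierarchy of HNN extensions. The difficulty is that the two associated subgroups of an extension may call for different normal forms in the base, so that a subword must know which normal form it belongs to. We store this information in the vertices of a finite graph.

To be precise, let $G$ be a group, and consider a finite directed graph in which every edge has a {\em value} in $G$. We call the vertices {\em objects} and the edges {\em arrows}. The value $\val(p)$ of a path $p$ is the product of the values of its arrows. A {\em terminal} is an additional symbol with a source object and a value in $G$. A {\em terminated path} is a path, possibly empty, followed by a terminal whose source is the target of the path.

\begin{definition}\label{def:system}
(1) A {\em system} for $G$ is such a graph together with a finite set of rules $p\ra q$, where $p$ and $q$ are paths with the same source, target and value. A rule may be applied to any subpath. We require:
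\begin{itemize}
\item[(S1)] There is no infinite sequence of rewritings.
\item[(S2)] For all objects $c,c'$ and all $g\in G$, exactly one irreducible path from $c$ to $c'$ has value $g$.
\end{itemize}
(2) A {\em port} for a subgroup $M\le G$ in a system is a finite set of terminals together with a finite set of rules $\pi\ra\pi'$, where $\pi$ and $\pi'$ are terminated paths with the same source and $\val(\pi)M=\val(\pi')M$. For the rules of the system and the port together, we require:
\begin{itemize}
\item[(P1)] There is no infinite sequence of rewritings of terminated paths.
\item[(P2)] For every object $c$ and coset $gM$, exactly one irreducible terminated path with source $c$ has its value in $gM$.
\end{itemize}
We say that $M$ {\em has a port in $G$} if it has a port in some system for $G$.

\noindent (3) A subgroup $M\le G$ is {\em extendable} if there is an element $g\in G$ of infinite order such that $\langle M,g\rangle=M*\langle g\rangle$ and $\langle M,g\rangle$ has a port in $G$.
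\end{definition}

A system with one object is exactly a finite complete rewriting system. Ports are a version, for several objects, of the compatibility condition of Gray and Linton~\cite{gl}. A related notion for autostackable groups appears in~\cite{bhs}.

Section~\ref{sec:notation} collects notation and background. In Section~\ref{sec:graphs} we construct systems for graphs of groups, and ports for two kinds of subgroups that fix no vertex of the Bass--Serre tree.

Section~\ref{sec:hnn} is concerned with returning to one object. Identifying the objects of a system for $G$ gives a rewriting system only for the free product of $G$ with a free group; the same unwanted free factor occurs in~\cite{pw,gl}. We show that an HNN extension can absorb this factor.

\smallskip
\noindent{\bf Theorem~\ref{thm:hnn}.} {\em Let $G$ be an HNN extension of a group $K$. Suppose that one associated subgroup is extendable in $K$ and the other has a port in $K$. Then $G$ has a finite complete rewriting system.}
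\smallskip

In Section~\ref{sec:magnus} we supply these hypotheses by induction on the length of the relator.

\smallskip
\noindent{\bf Theorem~\ref{thm:magnus}.} {\em Let $H=\langle X\mid r\rangle$, with $X$ finite and $r$ cyclically reduced. Every Magnus subgroup has a port in $H$. If $|X|\ge3$, if $e\in X$ occurs in $r$, and if $M=\langle X\smallsetminus\{e\}\rangle\ne H$, then $M$ is extendable.}
\smallskip

The remaining case, in which the base of the Magnus splitting has two generators, is treated in Section~\ref{sec:main}. There we complete the proof of the main result.

\smallskip
\noindent{\bf Theorem~\ref{thm:main}.} {\em Every finitely generated one-relator group has a finite complete rewriting system.}
\smallskip

\noindent{\bf Corollary~\ref{cor:auto}.} {\em Every finitely generated one-relator group is autostackable and has a prefix-closed regular set of normal forms.}
\smallskip

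\noindent{\bf Corollary~\ref{cor:bg}.} {\em Baumslag's nonmetabelian group, whose Dehn function is nonelementary, has a finite complete rewriting system.}

\section{Notation and background}\label{sec:notation}

\subsection{Systems and ports}

Given a port for $M$ and an object $c$, let $\rho_c$ denote the irreducible terminated path with source $c$ and value in $M$. The {\em mirror} of a system is obtained by reversing all arrows and both sides of all rules, and inverting all values. It is again a system for the same group.

Rewriting in a system still terminates if we are also allowed to delete the last arrow of a path, since restoring the deleted arrows would turn an infinite sequence into one violating (S1). It follows that $G$ itself has a port in every system for $G$: take a terminal of value $1$ at each object, and let the rules delete the last arrow. The trivial subgroup also has a port, with one terminal and no rules. Multiplying the values of all terminals on the right by $x^{-1}$ turns a port for $M$ into a port for $xMx^{-1}$.

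Let $\Phi$ be the free product of a finitely generated free group and a finite cyclic group, which may be trivial. Take as letters a free basis, its inverses, and the nontrivial elements of the cyclic factor. Free cancellation and the multiplication table of the cyclic factor form the {\em standard system} for $\Phi$, which has one object.

Suppose that $\Phi$ acts on the right of a set $\Xi$ with finitely many orbits and finitely generated stabilizers. A finite set $\Theta\subseteq\Xi$ is a {\em core} if for each $\xi\in\Xi$ there is exactly one reduced word $u$ that takes $\xi$ into $\Theta$ and is either empty or enters $\Theta$ from outside with its last letter. Every finite subset of $\Xi$ lies in a core. Indeed, take in each orbit the vertices of a finite connected subgraph of the Schreier graph that contains the given points and loops generating a stabilizer, and close this set under the cyclic factor. The rest of the Schreier graph then consists of branches of the Cayley graph of $\Phi$ (see~\cite{stallings}).

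\begin{lemma}\label{lem:free}
Every finitely generated subgroup $M\le\Phi$ has a port in the standard system.
\end{lemma}

\begin{proof}
Let $\Theta$ be a core in $M\backslash\Phi$. For $\theta=Mx\in\Theta$ take a terminal $\dm_\theta$ of value $x^{-1}$. Take the rule $b\,\dm_\theta\ra\dm_{\theta'}$ whenever $b$ is a letter, $\theta'\in\Theta$ and $\theta'b=\theta$. All rules reduce length. The word $u\dm_\theta$ has value in $hM$ if and only if $Mh^{-1}u=\theta$, so (P2) is the defining property of a core.
\end{proof}

\subsection{One-relator groups}\label{sub:magnus}

Let $H=\langle X\mid r\rangle$, where $r$ is nonempty and cyclically reduced. A {\em Magnus subgroup} is generated by a subset of $X$ that omits some letter occurring in $r$. By the Freiheitssatz it is free on that subset.

Suppose that $s\in X$ occurs in $r$ with exponent sum zero, and put $x_i=s^{-i}xs^i$ for $x\in X\smallsetminus\{s\}$. We call $i$ the {\em level} of $x_i$. A conjugate of $r$ can be written as a cyclically reduced word $r'$ in the $x_i$, shorter than $r$, whose least level is $0$ and whose greatest level is some $\nu>0$. Then $H$ is an HNN extension, with stable letter $s$, of
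\[
K=\langle x_i\ (x\ne s,\ 0\le i\le\nu)\mid r'\rangle .
\]
The associated subgroups are the Magnus subgroups $C_+=\langle x_i: i<\nu\rangle$ and $C_-=\langle x_i:i>0\rangle$. We call this the {\em Magnus splitting}. See~\cite[Chapter~IV.5]{ls} for these facts, and~\cite{serre} for graphs of groups.

\section{Graphs of groups and ports}\label{sec:graphs}

The first result is the form for systems of the combination theorem in~\cite{gl}.

\begin{proposition}\label{prop:comb}
Let $G$ be the fundamental group of a finite graph of groups. Suppose that each vertex group $G_v$ has a system $\sys_v$ with ports for all incident edge groups. Then $G$ has a system whose objects are those of the $\sys_v$, and in which every port of every $\sys_v$ remains a port for the same subgroup.
\end{proposition}

\begin{proof}
For an oriented edge $y$ from $v$ to $v'$, let $C_y\le G_v$ be the edge group. Let $t_y=t_{\bar y}^{-1}\in G$ be the usual element with $t_y^{-1}C_yt_y=C_{\bar y}$. Choose an object $o_y$ of $\sys_{v'}$. To the disjoint union of the $\sys_v$ add, for each terminal $\dm$ of the port for $C_y$, an arrow $\dm^y$ from the source of $\dm$ to $o_y$, with value $\val(\dm)t_y$. We call these arrows {\em crossings}. A terminated path $\pi$ of this port thus becomes a path $\pi^y$. We add two kinds of rules.
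\begin{itemize}
\item {\em Carries:} $\pi^y\ra\pi'^yw$ for each rule $\pi\ra\pi'$ of the port for $C_y$. Here $w$ is a loop at $o_y$ in $\sys_{v'}$ chosen to make the two values equal.
\item {\em Pinches:} $\dm^y\rho^{\bar y}\ra w$, where $\rho=\rho_{o_y}$ is taken in the port for $C_{\bar y}$. Here $w$ is a path in $\sys_v$ with the same source, target and value as the left side.
\end{itemize}

Pinches lower the number of crossings and the other rules preserve it. So an infinite sequence of rewritings would eventually contain no pinch. Cut the path after each crossing. The first part is then rewritten by the rules of one $\sys_v$ and one port, so it changes finitely often. After that nothing is inserted at the beginning of the second part, which therefore also changes finitely often, and so on. This proves (S1).

A path is irreducible if and only if all of its parts are irreducible and it does not backtrack in the Bass--Serre tree. Such a path follows a geodesic. By (P2), each part that ends in a crossing is determined by its source and by the edge of the tree that it crosses. The last part is determined by (S2) for the vertex system. This proves (S2). The same two arguments apply when the last part is terminated by a port of a vertex system.
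\end{proof}

We record a property of this system for later use.
\begin{itemize}
\item[$(*)$] The initial segment of an irreducible path, up to and including a given crossing, depends only on the source of the path and on the edge of the tree being crossed.
\end{itemize}

\begin{corollary}\label{cor:ports}
{\rm(i)} Finitely many subgroups that have ports in $G$ have ports in a common system for $G$.

{\rm(ii)} If a finitely generated free subgroup $D$ has a port in $G$, then so does every finitely generated subgroup of $D$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:comb} to $G*_GG$, and to $G*_DD$ using Lemma~\ref{lem:free}.
\end{proof}

\begin{proposition}\label{prop:freeact}
Let $G$ be an HNN extension of $K$, and suppose that both associated subgroups have ports in a system for $K$. Then $G$ has a system, with the same objects, in which every finitely generated subgroup acting freely on the Bass--Serre tree has a port.
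\end{proposition}

\begin{proof}
We use the mirror of the system in Proposition~\ref{prop:comb}. Let $v_0$ be the vertex stabilized by $K$, and fix an object $o$. By $(*)$, for each edge $f$ at $v_0$ there is a path $\tau_f$, consisting of one crossing followed by a path to $o$ without crossings, with the following property. An irreducible path with target $o$ and value $g$ ends with $\tau_f$ if and only if $gf$ is the last edge of the geodesic from $v_0$ to $gv_0$.

Let $M$ be a subgroup as in the statement, and let $T_M$ be an invariant subtree with finite quotient. Then $T_M$ is locally finite. Let $x_1v_0,\dots,x_kv_0$ represent its orbits of vertices, and take terminals $\dm_i$ at $o$ with values $x_i^{-1}$. If $p\dm_i$ has value in $hM$, then $\val(p)v_0$ lies in $hT_M$.

Suppose that $x_if$ lies in $T_M$. Then the translate of $T_M$ belonging to $\tau_f\dm_i$ contains $v_0$, so the coset of $\tau_f\dm_i$ has the form $k'x_j^{-1}M$ with $k'\in K$. Take the rule $\tau_f\dm_i\ra w\dm_j$, where $w$ has value $k'$ and no crossings.

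These finitely many rules lower the number of crossings, which gives (P1). If $p\dm_i$ is irreducible with value in $hM$, then $\val(p)v_0$ is the vertex of $hT_M$ nearest to $v_0$. As $M$ acts freely, this determines $i$ and $\val(p)$, and (P2) follows.
\end{proof}

The next result allows nontrivial stabilizers. It is the main step in the treatment of Magnus subgroups.

\begin{proposition}\label{prop:strip}
Let $H$ be the fundamental group of a graph of groups with two vertex groups $K$ and $P$, joined by two edges of types $+$ and $-$. Suppose that $P$ is free on a finite set $B$, that the edge group of type $\eps$ is the subgroup $D_\eps\le P$ generated by a subset $B_\eps\subseteq B$, and that the images of $D_+$ and $D_-$ in $K$ have ports in $K$. Let $M\le H$ preserve a subtree $T_M$ of the Bass--Serre tree $T$ such that:
\begin{enumerate}
\item $M\backslash T_M$ is finite, and the stabilizer in $M$ of each $P$-vertex of $T_M$ is finitely generated;
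\item each $K$-vertex of $T_M$ lies on exactly two edges of $T_M$, one of each type.
\end{enumerate}
Then $M$ has a port in $H$.
\end{proposition}

\begin{proof}
As in Proposition~\ref{prop:freeact}, the port moves the end of a path back along the translate of $T_M$. To do so it must know whether the last word in $P$ lies in an edge group, and by which type of edge the preceding $K$-vertex was entered. We first store these data in the objects.

\step{Step I. A system for $P$.}
Take three objects $m,m_+,m_-$. There is a loop at $m$ for each letter of $B^{\pm1}$, and a loop at $m_\eps$ for each letter of $B_\eps^{\pm1}$. There are also arrows $i_\eps$ from $m_\eps$ to $m$ and $j_\eps$ from $m$ to $m_\eps$, of value $1$. The rules are free cancellation at each object, together with
\[
i_\eps b\ra b\,i_\eps,\qquad j_\eps b\ra b\,j_\eps\quad(b\in B_\eps^{\pm1}),\qquad i_\eps j_\eps\ra1,\qquad j_\eps i_\eps\ra 1,
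\]
where $1$ denotes an empty path. These rules terminate. An irreducible path spells a reduced word $u$. If its source is $m_\eps$, then the longest prefix of $u$ over $B_\eps^{\pm1}$ is read at $m_\eps$ and the rest is read at $m$. If its source is $m$, then all of $u$ is read at $m$. An arrow $j_\delta$ can occur only at the very end. Thus (S2) holds.

The subgroup $D_\eps$ has a port with one terminal $\dm_\eps$, at $m_\eps$ and of value $1$. Its rules delete a letter of $B_\eps^{\pm1}$ standing immediately before $\dm_\eps$, before $j_\eps\dm_\eps$, or before $i_{-\eps}j_\eps\dm_\eps$.

\step{Step II. A system for $H$.}
Apply Corollary~\ref{cor:ports}(i) and Proposition~\ref{prop:comb}, letting the crossings of type $\eps$ from $K$ to $P$ end at $m_\eps$. Every path $w$ over $P$ in a carry or a pinch is a loop at some $m_\eps$ with value in $D_\eps$. We choose it to consist of letters read at $m_\eps$. Then no rule creates an arrow $i_\eps$ or $j_\eps$, and a rule that deletes no $j_\eps$ preserves the sequence of these arrows.

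Next replace each object $c$ by two objects $(c,\beta)$, where $\beta=\pm$ is called the {\em sign}. The arrow $j_\eps$ goes from $(m,\beta)$ to $(m_\eps,\eps)$, and all other arrows preserve the sign. Add {\em flips} $f$ from $(c,\beta)$ to $(c,-\beta)$, of value $1$. Take the rules $ff\ra1$ and $fj_\eps\ra j_\eps$, and $fx\ra xf$ for all remaining arrows $x$. Lift each old rule to both initial signs, appending a flip to its right side if the final signs differ. This can happen only when the rule deletes some $j_\eps$.

Erasing signs and flips shows that the lifted rules are used finitely often, and between their uses flips only vanish or move right. The irreducible paths are the lifts of the old ones, followed by at most one flip. So this is again a system for $H$.

\step{Step III. The port.}
Identify the $P$-vertices of $T$ with the cosets $xP$, and the edges of type $\eps$ with the cosets $xD_\eps$. Let $\Xi=\{Mx: xP\in T_M\}$, with $P$ acting on the right. Call $Mx$ {\em $\eps$-marked} if $xD_\eps$ lies in $T_M$. By (1) there is a core $\Theta\subseteq\Xi$ such that every edge of $T_M$ of type $\eps$ equals $xD_\eps$ for some $x$ with $Mx\in\Theta$.

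For each $\theta=Mx\in\Theta$, take a terminal $\dm_\theta$ of value $x^{-1}$ at each of the six objects $(m,\beta)$, $(m_\eps,\beta)$. The rules are as follows.
\begin{itemize}
\item[(a)] Delete an arrow $i_\eps$, $j_\eps$ or $f$ standing immediately before $\dm_\theta$.
\item[(b)] $b\,\dm_\theta\ra\dm_{\theta'}$, whenever $b\in B^{\pm1}$, $\theta'\in\Theta$ and $\theta'b=\theta$.
\item[(c)] $\dm_\theta\ra w\,\dm_{\theta'}$, whenever the terminal is at $(m_\eps,-\eps)$ and $\theta=Mx$ is $\eps$-marked.
\end{itemize}
To define the right side of (c), note that the $K$-vertex of $xD_\eps$ lies on a second edge of $T_M$. This edge is $x'D_{-\eps}$ for some $x'$ with $\theta'=Mx'\in\Theta$. We take for $w$ a path of value $x^{-1}x'$ that consists of letters at $m_\eps$, a crossing, a path over $K$, a crossing, and letters at $m_{-\eps}$. It contains no arrow $i_\delta$, $j_\delta$ or $f$, and so it ends at $(m_{-\eps},-\eps)$.

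\step{Step IV. Termination.}
In a sequence of rewritings the number of arrows $i_\eps,j_\eps$ is eventually constant. From then on no flips are created, so eventually (a) is no longer used. After that, only (c) can change the source of the terminal, and it leads to an object at which it does not apply. So (c) is used at most once more. What remains is rewriting in the system together with deletion of last arrows, which terminates.

\step{Step V. Uniqueness.}
Fix a source object and a coset $hM$, and put $T'=hT_M$. Call a terminated path {\em reduced} if no rule other than (c) applies to it. Such a path has no flips, and its last arrow is not $i_\eps$ or $j_\eps$.

Consider the reduced terminated paths that end at a given $P$-vertex $v$ of $T$. By $(*)$ they agree up to and including their last crossing. Let $g_0$ be the value of this common segment, which is empty if there is no crossing. The remaining path, which we call the {\em last block}, is determined by the reduced word $u$ that it spells. With the terminal $\dm_\theta$, the total value lies in $hM$ if and only if $\xi u=\theta$, where $\xi=Mh^{-1}g_0$. This requires $v\in T'$. If $v\in T'$, then the definition of a core gives exactly one reduced terminated path $\pi_v$ that ends at $v$ and has value in $hM$. We must show that (c) fails to apply to exactly one $\pi_v$.

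Rule (c) applies to $\pi_v$ if and only if, for some $\eps$, the last block begins at $m_\eps$, the word $u$ lies in $D_\eps$, the point $\theta$ is $\eps$-marked, and the final sign is $-\eps$. The two middle conditions together say that $\xi$ is $\eps$-marked. Indeed, being $\eps$-marked is invariant under $D_\eps$. Conversely, an $\eps$-marked $\xi$ is taken into $\Theta$ by a reduced word over $B_\eps^{\pm1}$, and $u$ is a prefix of that word. Thus these two conditions say that the edge $g_0D_\eps$ lies in $T'$.

Define the {\em root} to be the vertex of $T$ at which our paths start, unless the source lies over some $m_\eps$; in that case let it be the $K$-vertex of the edge $D_\eps$. For a $K$-vertex $k$ other than the root, let $\beta(k)$ be the type of the last edge of the geodesic from the root to $k$. If $k$ is the root, let $\beta(k)$ be the sign of the source.

Let $v$ be a $P$-vertex of $T'$ other than the root, and let $[k,v]$ be the last edge of the geodesic from the root, of type $\eps$ say. Then the last block of $\pi_v$ begins at $m_\eps$, and $g_0D_\eps=[k,v]$. The sign at the beginning of this block is $\beta(k)$. For if $k$ is the root, then no $j_\delta$ has occurred; otherwise the preceding path over $P$ ends with $j_{\beta(k)}$. Hence (c) applies to $\pi_v$ if and only if $[k,v]$ lies in $T'$ and its type differs from $\beta(k)$. If $v$ is the root, then the last block begins at $m$ and (c) does not apply.

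Let $n$ be the vertex of $T'$ nearest to the root. If $v$ has distance at least $2$ from $n$, then the last two edges of its geodesic lie in $T'$. They have different types by (2), so (c) applies. If $n$ is a $P$-vertex, then (c) does not apply to $\pi_n$. If $n$ is a $K$-vertex, then (c) applies to $\pi_v$ for exactly one of its two neighbors $v$ in $T'$. This proves (P2).
\end{proof}

\section{HNN extensions and finite complete rewriting systems}\label{sec:hnn}

\begin{lemma}\label{lem:collapse}
Let $\sys$ be a system for $K$ with $N+1$ objects, and let $F$ be free on $z_1,\dots,z_N$. Then $K*F$ has a system with one object in which $C*F$ has a port whenever $C\le K$ has a port in $\sys$.
\end{lemma}

\begin{proof}
Number the objects $0,\dots,N$ and put $z_0=1$. A triple $(i,k,j)$ with $k\in K$ will be called a {\em morphism} from $i$ to $j$. It represents the element $z_i^{-1}kz_j$ of $K*F$. This identifies $K*F$ with the universal group of the groupoid of morphisms. So every element of $K*F$ is uniquely a {\em reduced product}: a product of nonidentity morphisms in which no two consecutive factors are composable (see~\cite{higgins}).

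Regard the arrows of $\sys$ as letters, giving an arrow $x$ from $i$ to $j$ the value $z_i^{-1}\val(x)z_j$, and keep the same rules. A word splits into maximal paths, which we call {\em pieces}. A rewriting either lowers the number of pieces, or rewrites one piece and preserves its endpoints. This gives (S1). The irreducible words correspond to the reduced products, which gives (S2).

Now fix a port for $C$. The subgroup $C*F$ is generated by the {\em $C$-morphisms}, meaning those with $k\in C$. Every coset other than $C*F$ contains a reduced product whose last factor is not a $C$-morphism. Multiplying such a product by a reduced product of $C$-morphisms either changes only its last factor, or makes it end in a $C$-morphism. Hence the coset determines, and is determined by, the earlier factors together with the source $i$ and the coset $kC\ne C$ of the last factor $(i,k,j)$.

Give each terminal $\dm$ at $i$ the value $z_i^{-1}\val(\dm)$, and add a terminal $\dm_*$ of value $1$. If $u$ is a nonempty word whose last arrow ends at $c$, define the {\em expansion} of $u\dm_*$ to be $u\rho_c$. A word ending in an old terminal is its own expansion. Expansion preserves the coset of $C*F$. An expansion splits into pieces, of which the last is a terminated path. Call a terminated word {\em trivial} if its expansion is some $\rho_c$. There are finitely many trivial words. To the rules of the given port we add:
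\begin{itemize}
\item[(i)] $\pi\ra\dm_*$, for each trivial word $\pi$;
\item[(ii)] $p\dm_*\ra\pi'$, whenever $p$ is a nonempty path ending at $c$, and $p\rho_c\ra\pi'$ by a rule of $\sys$ or of the port whose left side has $p$ as a proper prefix.
\end{itemize}

Consider a rewriting whose result is not the irreducible word $\dm_*$. It lowers the number of pieces of the expansion, or rewrites one piece of the expansion, or is an application of (i) that preserves the expansion and lowers the number of symbols other than $\dm_*$. This proves (P1).

A terminated word other than $\dm_*$ is irreducible if and only if it has no trivial suffix and every piece of its expansion is irreducible. In that case the last piece is not a $\rho_c$, so its value in $K$ is not in $C$. Conversely, suppose that we are given an expansion with irreducible pieces whose last piece is not a $\rho_c$. It comes from exactly one irreducible word, obtained by replacing its longest suffix of the form $\rho_c$, if there is one, by $\dm_*$. By the description of cosets above, (P2) holds.
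\end{proof}

The change of splitting in the next proof is a sequence of folds, in the sense of~\cite{bf}.

\begin{theorem}\label{thm:hnn}
Let $G$ be an HNN extension of a group $K$. Suppose that one associated subgroup is extendable in $K$ and the other has a port in $K$. Then $G$ has a finite complete rewriting system.
\end{theorem}

\begin{proof}
Inverting the stable letter if necessary, write
\[
G=\langle K,s\mid s^{-1}cs=\psi(c)\ (c\in C)\rangle,
\]
where $C^\sharp=C*\langle g\rangle\le K$ and $\psi(C)$ have ports, and $g$ has infinite order. By Corollary~\ref{cor:ports}(i) the ports lie in a common system, with $N+1$ objects say. Let $F$ be free on $z_1,\dots,z_N$, and put
\[
V=K*F*\langle z_{N+1}\rangle,\qquad E=C^\sharp*F,\qquad E'=\psi(C)*F*\langle z_{N+1}\rangle .
\]
Since $E=C*\langle g\rangle*F$, the map $\psi$ extends to an isomorphism $E\ra E'$ with $g\mapsto z_1$ and $z_i\mapsto z_{i+1}$. Eliminating the generators $z_i=s^{-i}gs^i$ shows that the corresponding HNN extension of $V$ is $G$.

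By Lemma~\ref{lem:collapse}, $K*F$ has a system with one object and with ports for $E$ and $\psi(C)*F$. Adjoin the letters $z_{N+1}^{\pm1}$ and their cancellation rules, to obtain a system for $V$ with one object. By the normal form theorem for free products, the first port is still a port for $E$, and the second becomes a port for $E'$ once we add the rules $z_{N+1}^{\pm1}\dm_*\ra\dm_*$. Termination is preserved because the new rules lower the number of letters $z_{N+1}^{\pm1}$. Proposition~\ref{prop:comb} now gives a system for $G$ with one object.
\end{proof}

\section{Magnus subgroups}\label{sec:magnus}

When no generator has exponent sum zero, the classical induction embeds the group in a larger one. We avoid this by working in an infinite cyclic cover, following Masters~\cite{masters} and Linton~\cite{linton}.

\begin{theorem}\label{thm:magnus}
Let $H=\langle X\mid r\rangle$, with $X$ finite and $r$ cyclically reduced. Every Magnus subgroup has a port in $H$. If $|X|\ge3$, if $e\in X$ occurs in $r$, and if $M=\langle X\smallsetminus\{e\}\rangle\ne H$, then $M$ is extendable.
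\end{theorem}

\begin{proof}
We prove both statements by induction on the length of $r$. By Corollary~\ref{cor:ports}(ii), for the first statement it suffices to treat $M=\langle X\smallsetminus\{e\}\rangle$, where $e$ occurs in $r$.

\step{Case 1: Suppose that $r=e^n$.}
Then $H=M*\Z/n\Z$, and Lemma~\ref{lem:free} gives a port for $M$. If $|X|\ge3$ and $M\ne H$, then $|n|\ge2$. For any $b\in X\smallsetminus\{e\}$ we then have $\langle M,ebe^{-1}\rangle=M*\langle ebe^{-1}\rangle$, and Lemma~\ref{lem:free} applies again.

\step{Case 2: Suppose that $e$ has exponent sum zero in $r$.}
Consider the Magnus splitting with stable letter $e$. The subgroup $M$ is generated by the letters of level $0$, so it is a Magnus subgroup of the base $K$. If $|X|\ge3$, fix a letter of level $\nu$ that occurs in $r'$, and let $g$ be another letter of level $\nu$. Then $M*\langle g\rangle$ is also a Magnus subgroup of $K$. By induction these subgroups and $C_\pm$ have ports in $K$. Corollary~\ref{cor:ports}(i) and Proposition~\ref{prop:comb} give ports in $H$.

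\step{Case 3: Suppose that $e$ has nonzero exponent sum and that a letter $t\ne e$ occurs in $r$.}
There are coprime integers $\alpha>0$ and $\beta$ such that the homomorphism $\chi$ with $\chi(t)=\alpha$, $\chi(e)=\beta$ and $\chi(x)=0$ for all other $x\in X$ kills $r$. The corresponding cover of the rose on $X$ has vertex set $\Z$ and an edge $x_i$ from $i$ to $i+\chi(x)$ for each $x\in X$ and $i\in\Z$. Let $\tau$ be the deck transformation $i\mapsto i+1$. The word $r$ lifts to an immersed closed path $\tilde r$. Let $e_\mu$ and $e_\nu$ be the lifts of $e$ on $\tilde r$ of least and greatest index.

The edges $e_i$, taken modulo $\alpha$, join the residue classes modulo $\alpha$ in a single cycle. As $e$ has nonzero exponent sum, $\tilde r$ winds around this cycle. Hence $\nu-\mu\ge\alpha-1$.

Choose $L>\alpha$ so that all vertices of $\tilde r$ and of $e_\mu,\dots,e_\nu$ lie in $[-L+1,L-1]$. Let $Y^0$ be the graph with vertices $-L,\dots,L$ and all edges between them other than lifts of $e$. Put
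\[
Y=Y^0\cup e_\mu\cup\dots\cup e_\nu,\qquad Y_+=Y-e_\mu,\qquad Y_-=Y-e_\nu .
\]
The lifts of $t$ connect each residue class, and any $\alpha-1$ consecutive lifts of $e$ connect the classes to each other. So $Y\cap\tau Y$, $Y_+$ and $Y_-$ are connected.

Let $K=\pi_1(Y)/\langle\!\langle\tilde r\rangle\!\rangle$ and $D_\pm=\pi_1(Y_\pm)$. The lifts of $t$ in $Y$ extend to a maximal tree of $Y$ contained in $Y_+$. Collapsing this tree gives a one-relator presentation of $K$. Its relator is cyclically reduced and is shorter than $r$, because $t$ occurs in $r$. In this presentation $D_+$ is the Magnus subgroup that omits only $e_\mu$. The same applies to $D_-$ and $e_\nu$. So the induction hypothesis is available for both $D_+$ and $D_-$.

\step{Case 3.1: Suppose further that $\mu=\nu$.}
Then $\alpha=1$, and $D=D_+=\pi_1(Y^0)$ is a finitely generated subgroup of the free group $M$. Let $e'=t^\mu et^{-\mu-\beta}$. The free group on $X$ is $M*\langle e'\rangle$, and $\pi_1(Y)=D*\langle e'\rangle$ contains a conjugate of $r$. Therefore $H=K*_DM$, and $M$ has a port by Lemma~\ref{lem:free} and Proposition~\ref{prop:comb}.

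If $|X|\ge3$ and $M\ne H$, then $K$ has at least three generators and $D\ne K$. By induction some subgroup $D*\langle g\rangle$, with $g$ of infinite order, has a port in $K$. Now
\[
H=K*_{D*\langle g\rangle}\bigl(M*\langle g\rangle\bigr),
\]
and the same two results give a port for the free vertex group $M*\langle g\rangle$.

\step{Case 3.2: Suppose further that $\mu<\nu$.}
Let $Q=Y_+\cup\tau Y_-$ and $P=\pi_1(Q)$. The two subgraphs $Y_+$ and $\tau Y_-$ meet in the connected graph $Y\cap\tau Y$. Extending a maximal tree of this intersection to $Q$ gives a basis of $P$ in which $\pi_1(Y_+)$ and $\pi_1(\tau Y_-)$ are generated by subsets.

Let $\mathcal X$ be the following graph of spaces. One vertex space is $Y$ with a disc attached along $\tilde r$, and the other is $Q$. The edge spaces are $Y_+$ and $Y_-$, the latter being attached to $Q$ by $\tau$. Each cell of the cyclic cover belongs to a nonempty finite run of consecutive terms of the sequence $\dots,Y,Q,\tau Y,\tau Q,\dots$, and consecutive terms meet in translates of the edge spaces. So the natural map from $\mathcal X$ to the presentation complex of $H$ is a homotopy equivalence. Thus $H$ splits as in Proposition~\ref{prop:strip}. Let $T$ be the Bass--Serre tree.

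Deleting all lifts of $e$ and the disc leaves a graph of spaces $\mathcal Z$. For the same reason, it is homotopy equivalent to the rose on $X\smallsetminus\{e\}$, and so $\pi_1(\mathcal Z)=M$. Write $Q^0=Y^0\cup\tau Y^0$. The vertex spaces of $\mathcal Z$ are the components of $Y^0$ and of $Q^0$. The edge spaces of each type are the components of $Y^0$.

If $|X|\ge3$, we also define a larger graph of spaces $\mathcal Z'$. Choose $b\in X\smallsetminus\{e,t\}$. The graph $Q$ is connected, has a loop $b_i$ at every vertex, and contains $e_\nu$. So it contains an immersed path $q$ that begins with $e_\nu$ and ends with $b_{-L}$. Let $p$ be a shortest path in $Q$ from $-L$ to $L+1$. Attach to $Q^0$, at the initial vertex of $q$, a segment mapped to $q$, and attach at the far end of this segment a circle mapped to $b_{-L}\,p\,b_{L+1}\,p^{-1}$. The enlarged vertex space immerses in $Q$. The new circle maps into neither $Y_+$ nor $\tau Y_-$, since $b_{L+1}\notin Y_+$ and $b_{-L}\notin\tau Y_-$. We keep the same edge spaces, so $\pi_1(\mathcal Z')=M*\Z$.

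We claim that the Bass--Serre tree of $\mathcal Z$, and that of $\mathcal Z'$, embeds in $T$. It suffices to check local injectivity. A $K$-vertex has exactly two edges, of different types. Suppose that two edges of type $+$ at a $P$-vertex had the same image. The corresponding lifts of edge spaces would be joined by a reduced path in the vertex space that has both ends in $Y^0$, maps into $Y_+$, and is not contained in $Y^0$. This path cannot enter the new segment, since it would then have to go around the new circle. So it lies in $Q^0\cap Y_+=Y^0$, a contradiction. The argument for type $-$ is the same.

The vertex groups of $\mathcal Z$ and $\mathcal Z'$ are finitely generated, and they inject into $K$ or $P$. Hence $\pi_1(\mathcal Z')=M*\Z$ embeds in $H$. The two embedded trees satisfy conditions (1) and (2) of Proposition~\ref{prop:strip}. So $M$ has a port, and when $|X|\ge3$ it is extendable.
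\end{proof}

\section{One-relator groups}\label{sec:main}

A solvable group has no infinite extendable subgroup, so solvable Baumslag--Solitar groups need a direct argument. For $n=2$, compare the rewriting systems for iterated Baumslag--Solitar groups in~\cite{hm}.

\begin{lemma}\label{lem:bs}
For $n\ne0$, the group $\langle a,b\mid aba^{-1}=b^n\rangle$ has a system with one object in which both $\langle a\rangle$ and $\langle b\rangle$ have ports.
\end{lemma}

\begin{proof}
Throughout, $\delta$ and $\delta'$ range over $\pm1$.

\step{Case 1: Suppose that $|n|\ge2$.}
Take the letters $b^{\pm1}$, $\bar a=a^{-1}$, and $a_d=b^da$ for $0\le d<|n|$. Take the rules
\[
b^\delta b^{-\delta}\ra1,\quad b^\delta a_d\ra a_{d'}b^\kappa,\quad b^\delta\bar a\ra\bar ab^{n\delta},\quad a_d\bar a\ra b^d,\quad\bar aa_0\ra1,
\]
where $d+\delta=d'+n\kappa$, so that $|\kappa|\le1$. This is the system of Proposition~\ref{prop:comb} for the splitting with base $\langle b\rangle$, so $\langle b\rangle$ has a port. The irreducible words are $\bar a^ia_{d_1}\cdots a_{d_k}b^j$, with $d_1\ne0$ if $i,k>0$.

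For $\langle a\rangle$, take terminals $\dm_j$ of value $b^j$ for $|j|<|n|$, and the rules
\begin{align*}
b^\delta\dm_j&\ra\dm_{j+\delta}&&\text{if }|j+\delta|<|n|,\\
b^\delta\dm_j&\ra a_0\dm_\kappa&&\text{if }j+\delta=n\kappa\text{ with }\kappa=\pm1,\\
a_d\dm_j&\ra\dm_{d+nj}&&\text{if }|d+nj|<|n|,\\
\bar a\dm_0&\ra\dm_0 .
\end{align*}
No rule increases the number of letters $\bar a$. Once this number is constant, the prefix ending at the last $\bar a$ changes finitely often. Each later step lowers the number of letters $b^{\pm1}$, or preserves it and lowers the number of letters $a_d$, or preserves both and moves a letter $b^{\pm1}$ to the right. This proves (P1).

In the trivial coset the only irreducible terminated word is $\dm_0$. Given $g\notin\langle a\rangle$, let $j_l$ be the final exponent of $b$ in the normal form of $ga^l$. Then $j_{l-1}=d+nj_l$ for some $0\le d<|n|$. So $|j_{l-1}|<|n|$ implies $|j_l|\le1<|n|$. The irreducible terminated words for $g\langle a\rangle$ correspond to the integers $l$ with $|j_l|<|n|\le|j_{l-1}|$. There is at most one such $l$ by the implication just noted, and at least one by (P1).

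\step{Case 2: Suppose that $|n|=1$.}
Put $c=a^2b$. Then $b$ and $c$ form a basis of a free abelian subgroup of index $2$. Take the letters $b^{\pm1},c^{\pm1},a$. The rules are free cancellation and
\[
b^\delta c^{\delta'}\ra c^{\delta'}b^\delta,\qquad aa\ra cb^{-1},\qquad ax\ra w_xa\quad(x\in\{b^{\pm1},c^{\pm1}\}),
\]
where $w_x$ is a word in $b^{\pm1},c^{\pm1}$ representing $axa^{-1}$. The irreducible words are $c^kb^j$ and $c^kb^ja$.

Each port has one terminal $\dm$, of value $1$. For $\langle b\rangle$ take $b^\delta\dm\ra\dm$ and $b^\delta a\dm\ra a\dm$, which leaves the representatives $c^k$ and $c^ka$. For $\langle a\rangle$ take $a\dm\ra\dm$ and $b^\delta\dm\ra c^\delta\dm$, which leaves the representatives $c^k$.

To see termination, wait until the number of letters $a$ is constant, and consider the subwords between them from right to left. Once the subwords to its right are fixed, a subword can only become shorter, lose a letter $b^{\pm1}$, or have such a letter moved to the right.
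\end{proof}

\begin{theorem}\label{thm:main}
Every finitely generated one-relator group has a finite complete rewriting system.
\end{theorem}

\begin{proof}
Let $G=\langle X\mid r\rangle$. We use induction on $|X|$. If $|X|\le1$ or $r$ is trivial, then $G$ is cyclic or free. Otherwise, after Nielsen transformations, we may assume that $r$ is cyclically reduced and that some $s\in X$ has exponent sum zero in $r$. If $s$ does not occur in $r$, then $G$ is the free product of $\Z$ and a one-relator group with fewer generators. In that case we add the cancellation rules for $s$ to a system for the latter group.

So suppose that $s$ occurs in $r$, and let $K$, $C_\pm$ and $\nu$ be as in Section~\ref{sub:magnus}. If $K$ is free, then Lemma~\ref{lem:free} and Proposition~\ref{prop:comb} give a system for $G$ with one object. Assume that $K$ is not free. By Theorem~\ref{thm:magnus}, both $C_+$ and $C_-$ have ports in $K$. By Theorem~\ref{thm:hnn} and Proposition~\ref{prop:comb}, it suffices to show either that one of them is extendable, or that both have ports in a system for $K$ with one object.

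\step{Case 1: Suppose that $|X|\ge3$.}
Fix a letter of level $\nu$ that occurs in the relator of $K$, and let $g$ be another letter of level $\nu$. Then $C_+*\langle g\rangle$ is a Magnus subgroup, so $C_+$ is extendable.

\step{Case 2: Suppose that $|X|=2$ and $\nu\ge2$.}
Then $K$ has at least three generators, and $C_+$ omits exactly one of them. Since $K$ is not free, $C_+\ne K$. Theorem~\ref{thm:magnus} shows that $C_+$ is extendable.

\step{Case 3: Suppose that $|X|=2$ and $\nu=1$.}
Then $K$ is a one-relator group on two generators $a,b$, and the associated subgroups are $\langle a\rangle$ and $\langle b\rangle$. Choose an epimorphism $\chi\colon K\ra\Z$, and name the generators so that $\chi(a)\ne0$. Choose a basis $u,v$ of the free group on $a,b$ with $\chi(u)=1$ and $\chi(v)=0$. If $\chi(b)=0$, take $u=a^{\pm1}$ and $v=b$.

The relator of $K$ has exponent sum zero in $u$. So $K$ is an HNN extension, with stable letter $u$, of a group $K'$ containing $v$. If $u$ occurs in the cyclically reduced relator, this is the Magnus splitting. If not, then $K'$ is a nontrivial finite cyclic group and the associated subgroups are trivial. In both cases the associated subgroups are finitely generated, free, and have ports in $K'$. Let $T$ be the Bass--Serre tree, with its invariant orientation. Every element outside $\ker\chi$ is hyperbolic on $T$.

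\step{Case 3.1: Suppose that both associated subgroups are proper in $K'$.}
Every vertex of $T$ has at least two incoming and two outgoing edges. Choose an edge $f$ with exactly one endpoint on the axis of $a$. At its other endpoint choose an incoming edge and an outgoing edge, both different from $f$. An element $g\in K$ carrying the first to the second is hyperbolic, and its axis contains both. So the two axes are disjoint and are joined by $f$.

Their images modulo $\langle a\rangle$ and $\langle g\rangle$, together with $f$, form a graph consisting of two circles joined by an edge. Its universal cover maps to $T$ by an equivariant locally injective map, which is therefore an embedding. Hence $\langle a,g\rangle$ is free on $a,g$ and acts freely on $T$. By Proposition~\ref{prop:freeact}, $\langle a\rangle$ is extendable.

\step{Case 3.2: Suppose that an associated subgroup equals $K'$, and that $\chi(b)\ne0$.}
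Then $K'$ is free, so by Lemma~\ref{lem:free} both associated subgroups have ports in its standard system. The groups $\langle a\rangle$ and $\langle b\rangle$ act freely on $T$. Proposition~\ref{prop:freeact} gives ports for both in a system for $K$ with one object.

\step{Case 3.3: Suppose that an associated subgroup equals $K'$, and that $\chi(b)=0$.}
Again $K'$ is free, and now $b\in K'$. If $K'$ has rank at least $2$, choose $g\in K'$ not commuting with $b$. Then $\langle b,g\rangle$ is free on $b,g$, and it has a port in $K$ by Lemma~\ref{lem:free} and Proposition~\ref{prop:comb}. So $\langle b\rangle$ is extendable. If $K'$ has rank $1$, then it is generated by one of $b$ and $u^{-1}bu$, and the other is a nontrivial power of this generator. Hence, after inverting $a$ if necessary, $K=\langle a,b\mid aba^{-1}=b^n\rangle$ with $n\ne0$. Lemma~\ref{lem:bs} completes the proof.
\end{proof}

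The irreducible words of a finite complete rewriting system form a prefix-closed regular language, and a group with such a system is autostackable~\cite{bhh}. This gives the following.

\begin{corollary}\label{cor:auto}
Every finitely generated one-relator group is autostackable and has a prefix-closed regular set of normal forms.
\end{corollary}

Baumslag's nonmetabelian group $\langle a,s\mid(sas^{-1})a(sa^{-1}s^{-1})=a^2\rangle$ has nonelementary Dehn function~\cite{gersten,platonov}. So Theorem~\ref{thm:main} also answers the question recorded in~\cite{hmp}.

\begin{corollary}\label{cor:bg}
Baumslag's nonmetabelian group, whose Dehn function is nonelementary, has a finite complete rewriting system.
\end{corollary}

\end{document}
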